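\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Elliptic measure for equations in non-divergence form]{Absolute continuity of elliptic measure and weighted $L_p$-solvability for equations in non-divergence form with singular measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

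\subjclass[2020]{35J25, 35J70, 35J75, 42B37, 31B35}
\keywords{Equations in non-divergence form, singular and measurable coefficients, elliptic measure, $L_p$ Dirichlet problem, adjoint solutions}

\begin{abstract}
We consider the operator $a_{ij}(x')D_{ij}+x_d^{-1}b_i(x')D_i$ in the upper half space. The coefficients are merely measurable, and no smallness or block structure is assumed. We prove that the elliptic measure and the Lebesgue measure on the boundary are mutually absolutely continuous, with $A_\infty$ bounds depending only on the dimension and the ellipticity. Consequently, the Dirichlet problem is solvable in weighted $L_p$ spaces for large $p$. When $b=0$, the same holds above any Lipschitz graph. This is the non-divergence form counterpart of the theorems of Jerison--Kenig and Hofmann--Kenig--Mayboroda--Pipher. The proof rests on a Carleson condition in which the oscillation of the coefficients is measured in a negative H\"older norm against adjoint solutions, and on an auxiliary Bellman equation.
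\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge2$, and write points of $\bR^d_+=\bR^{d-1}\times(0,\infty)$ as $x=(x',x_d)$. We study the operator
\begin{equation}\label{op}
\cL u=a_{ij}D_{ij}u+\frac{b_i}{x_d}D_iu .
\end{equation}
The matrix $a=(a_{ij})$ is symmetric, and for some $\nu\in(0,1)$,
\begin{equation}\label{ell}
\nu|\xi|^2\le a_{ij}\xi_i\xi_j\le\nu^{-1}|\xi|^2\quad(\xi\in\bR^d),\qquad |b|\le\nu^{-1}.
\end{equation}
To ensure that the associated diffusion reaches the boundary, we assume
\begin{equation}\label{hit}
a_{dd}-b_d\ge\nu .
\end{equation}
Our subject is the Dirichlet problem
\begin{equation}\label{dir}
\cL u=0\quad\text{in }\bR^d_+,\qquad u=f\quad\text{on }\partial\bR^d_+=\bR^{d-1},
\end{equation}
when $f\in L_p$ and the coefficients are arbitrary measurable functions of $x'$.

The choice $b_j=\alpha a_{dj}$ with $\alpha\in(-1,1)$ gives the operator of Dong and Phan \cite{DP}. They obtained weighted Sobolev estimates under a conormal boundary condition. Their coefficients are measurable in $x_d$, have small mean oscillation in $x'$, and satisfy $a_{dj}=0$ for $j<d$. One motivation for this operator is the extension problem for fractional powers \cite{CS,SV}. If the operator whose power is taken has rough coefficients, then the roughness lies in $x'$, and there is no dependence on $x_d$. Sobolev estimates are in general false for such coefficients; see \cite{Do}, and \cite{LST} for the failure even of $W^1_1$-estimates. What can still be expected is an $L_p$-estimate of the nontangential maximal function. This amounts to quantitative absolute continuity of the elliptic measure, known as the $A_\infty$ property.

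We recall what is known about this question. For the Laplacian in Lipschitz domains it was answered by Dahlberg \cite{Da}. For divergence form operators with measurable coefficients independent of $x_d$, the $A_\infty$ property was proved by Jerison and Kenig \cite{JK} for symmetric matrices. Nonsymmetric matrices were treated by Kenig, Koch, Pipher, and Toro \cite{KKPT} when $d=2$, and by Hofmann, Kenig, Mayboroda, and Pipher \cite{HKMP} in all dimensions, using the solution of the Kato problem. See \cite{HLM} for degenerate equations.

In non-divergence form, the elliptic measure may be singular if no condition is imposed in the transversal direction \cite{MMS}. Positive results are available under Carleson conditions on the size of the oscillation, or of a perturbation, of the coefficients \cite{DPP,Ri}, in the spirit of \cite{FKP,KP}. A general measurable function of $x'$ satisfies no such condition. Escauriaza, Hidalgo-Palencia, and Hofmann \cite{EHH} developed a Kato theory in non-divergence form under the additional assumption that the adjoint solution is an $A_2$ weight. To the best of our knowledge, the non-divergence form analogue of \cite{JK,HKMP} has remained open for $d\ge3$, even when $b=0$. We prove it here.

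We need some notation. Balls in $\bR^d$ and $\bR^{d-1}$ are denoted by $B_r(x)$ and $B'_r(x')$, and $[\,\cdot\,]_\gamma$ is the H\"older seminorm. We write $\cM$ for the uncentered maximal operator on $\bR^{d-1}$ and $A_p$ for the Muckenhoupt classes. We set
\[
\Delta(x)=B'_{x_d}(x'),\qquad u^*(y')=\sup\{|u(x)|:\ y'\in\Delta(x)\}.
\]
If the coefficients are smooth and $f$ is bounded and continuous, then \eqref{dir} has a unique bounded solution. It has the form $u(x)=\int f\,d\omega^x$ with probability measures $\omega^x$; see Section \ref{sec-measure}. For measurable $a(x')$ and $b(x')$, an \emph{elliptic measure} is any family $\{\omega^x\}$ that is a weak limit of these measures along a sequence of smooth coefficients of $x'$ which satisfy \eqref{ell}--\eqref{hit} and converge to $a,b$ almost everywhere. Such a family always exists. In view of \cite{Na} we do not assert that it is unique, and our results hold for every choice.

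\begin{theorem}\label{thm1}
There are $p_0\in(1,\infty)$ and $N$, depending only on $d$ and $\nu$, with the following property. Let $a=a(x')$ and $b=b(x')$ be measurable and satisfy \eqref{ell} and \eqref{hit}, and let $\{\omega^x\}$ be an elliptic measure of $\cL$.
\begin{itemize}
\item[(i)] Each $\omega^x$ is mutually absolutely continuous with the Lebesgue measure. For every bounded continuous $f$,
\begin{equation}\label{upper}
\int|f|\,d\omega^x\le N\sup_{R\ge x_d}\Big(\fint_{B'_R(x')}|f|^{p_0}\Big)^{1/p_0},
\end{equation}
and for every Borel set $E\subset\Delta(x)$ with $|E|>0$,
\begin{equation}\label{lower}
\omega^x(E)\ge\exp\big(-N|\Delta(x)|/|E|\big).
\end{equation}
In particular, the density $k^x$ of $\omega^x$ satisfies the reverse H\"older bound
\[
\|k^x\|_{L_{p_0/(p_0-1)}}\le Nx_d^{-(d-1)/p_0}.
\]
\item[(ii)] Let $p\in(p_0,\infty)$, $w\in A_{p/p_0}$, and $f\in L_p(\bR^{d-1},w)$. Then $u(x)=\int f\,d\omega^x$ converges nontangentially to $f$ almost everywhere, and
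\[
\|u^*\|_{L_p(w)}\le N(d,\nu,p,[w]_{A_{p/p_0}})\,\|f\|_{L_p(w)} .
\]
\item[(iii)] Every bounded strong solution $u\in W^2_{d,\mathrm{loc}}(\bR^d_+)\cap C(\overline{\bR^d_+})$ of \eqref{dir} is given by $u(x)=\int f\,d\omega^x$. Hence it satisfies these estimates.
\end{itemize}
\end{theorem}

A Lipschitz graph cannot be flattened within the class of non-divergence form operators with coefficients independent of $x_d$. The next result is therefore a separate statement.

\begin{theorem}\label{thm2}
Let $\psi$ be a Lipschitz function on $\bR^{d-1}$ and $\Omega=\{x_d>\psi(x')\}$. Let $\cL=a_{ij}(x')D_{ij}$, where $a$ is measurable and satisfies \eqref{ell}. Identify $\partial\Omega$ with $\bR^{d-1}$ by projection, and replace $x_d$ by $x_d-\psi(x')$ in the definition of $\Delta(x)$ and in the estimates. Then all assertions of Theorem \ref{thm1} hold in $\Omega$, with constants that also depend on $\|D\psi\|_{L_\infty}$.
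\end{theorem}

\begin{remark}
We add four comments on these theorems.
\begin{itemize}
\item[(i)] Theorem \ref{thm1} covers $b_j=\alpha a_{dj}$ for every $\alpha<1$, with no condition on $a_{dj}$. It also covers the Heston type operators $x_da_{ij}D_{ij}+b_iD_i=x_d\cL$.
\item[(ii)] Two special cases with $b=0$ follow from earlier work. If $d=2$, the equation can be written in divergence form and \cite{KKPT} applies. If the boundary is flat and $a_{dj}=0$ for $j<d$, then $x_dW(x')$, with $W$ from Lemma \ref{lem-W}, is an adjoint solution, and one can use \cite{Ba,FGMS,FS}. The difficulty comes from the mixed coefficients, the drift, and the graph.
\item[(iii)] For smooth coefficients, $u=\int f\,d\omega^x$ is a classical solution. In general it is a locally uniform limit of classical solutions of the approximating equations.
\item[(iv)] We do not determine the optimal $p_0$, and we do not treat parabolic equations.
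\end{itemize}
\end{remark}

The proof uses no square root estimate. The Green function of $\cL$ is a H\"older continuous multiple of a fixed weight $W(x')$. Hence, when $\cL$ is compared with a smooth operator, the difference of the coefficients is only ever integrated against H\"older functions times $W$. In this weak sense every bounded function of $x'$ satisfies a Carleson condition, by the orthogonality of martingale differences. We then show that the weak Carleson condition already implies \eqref{upper} and \eqref{lower}. This criterion, Theorem \ref{thm-crit}, allows the coefficients to depend on all variables.

Several ingredients are borrowed. The weak norm is a weighted version of Wilson's intrinsic square function \cite{Wi}. The principle that rapid oscillations need not destroy absolute continuity appears, for locally periodic coefficients in divergence form, in \cite{DGQM}. The integration by parts in Step 4 of the proof of Proposition \ref{prop-log} is that of \cite{KP}, and the passage from \eqref{lower} to \eqref{upper} follows the idea of \cite{BL}.

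Section \ref{sec2} collects facts on adjoint solutions, weights, and Bellman equations. Section \ref{sec3} proves the criterion. Section \ref{sec4} verifies it for coefficients depending only on $x'$ and ends with the proofs of Theorems \ref{thm1} and \ref{thm2}.

\section{Preliminaries on adjoint solutions and weighted inequalities}\label{sec2}

We use the Krylov--Safonov estimates and the Aleksandrov maximum principle \cite[Chapter 9]{GT} freely. The letter $N$ denotes constants that may change from line to line. They never depend on the smoothness of $a$ and $b$.

\subsection{Adjoint solutions}
For $L=a_{ij}D_{ij}+\beta_iD_i$, an \emph{adjoint solution} is a solution of
\[
L^*G:=D_{ij}(a_{ij}G)-D_i(\beta_iG)=0 .
\]
The following lemma is known \cite{Ba,FGMS,FS}. We include a proof to make the dependence of the constants clear.

\begin{lemma}\label{lem-adj}
Let $d\ge2$, and let $L$ have smooth coefficients in $B_{8r}$, with $a$ as in \eqref{ell} and $r|\beta|\le\nu^{-1}$. Let $G_1,G_2$ be positive adjoint solutions in $B_{8r}$, and put $g=G_1/G_2$. Then
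\[
\int_{B_{2r}}G_1\le N\int_{B_r}G_1,\qquad \sup_{B_r}g+r^{\sigma}[g]_{\sigma,B_r}\le N\inf_{B_r}g,
\]
where $N$ and $\sigma\in(0,1)$ depend only on $d$ and $\nu$.
\end{lemma}

\begin{proof}
Take $r=1$, and let $G$ be a positive adjoint solution in $B_8$. The quotient of any adjoint solution by $G$ satisfies an elliptic equation without zeroth-order term. So there is an adjoint solution $v$ in $B_6\setminus\overline{B_4}$ which equals $G$ on $\partial B_4$ and $0$ on $\partial B_6$, and $v\le G$. Extend $v$ by $G$ in $B_4$. Then $-L^*v=\mu$ is a nonnegative measure on $\partial B_4$. If $\Gamma$ is the Green function of $L$ in $B_6$, it follows that
\[
G(y)=\int\Gamma(x,y)\,\mu(dx),\qquad y\in B_4 .
\]
Fix $x_0\in\partial B_4$. For $y\in B_2$, the Harnack inequality in $x$ shows that $\Gamma(x,y)$ and $\Gamma(x_0,y)$ are comparable for all $x\in\partial B_4$. Thus $G$ is comparable on $B_2$ to a constant multiple of $\Gamma(x_0,\cdot)$.

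This gives $\sup_{B_2}g\le N\inf_{B_2}g$. Applying this inequality in smaller balls to the quotients $\sup g-g$ and $g-\inf g$, we obtain the H\"older estimate in the usual way.

Finally, $\int_{B_2}\Gamma(x_0,y)\,dy\le N$ by the maximum principle. The function $\int_{B_1}\Gamma(\cdot,y)\,dy$ is at least $N^{-1}(1-|x|^2)$ in $B_1$. By the weak Harnack inequality it is at least $N^{-1}$ at $x_0$. This proves the doubling property.
\end{proof}

For a weight $W$ on $\bR^{d-1}$ we write $W(E)=\int_EW$.

\begin{lemma}\label{lem-W}
Let $a=a(x')$ be smooth and satisfy \eqref{ell}. There is a smooth function $W>0$ on $\bR^{d-1}$ such that $\sum_{i,j<d}D_{ij}(a_{ij}W)=0$ and
\begin{equation}\label{Ainf}
\big(|E|/|R|\big)^{q}\le N\,W(E)/W(R)
\end{equation}
for all cubes $R$ and measurable $E\subset R$. Here $q$ and $N$ depend only on $d$ and $\nu$.
\end{lemma}

\begin{proof}
If $d=2$, take $W=1/a_{11}$. Otherwise, consider the Green function of $\sum_{i,j<d}a_{ij}D_{ij}$ in $B'_{2m}$, with its first variable fixed on $\partial B'_m$. Normalize it to equal $1$ at the origin. By the classical Harnack inequality, a subsequence converges as $m\to\infty$ to a positive solution $W$.

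Fabes and Stroock \cite{FS} proved that nonnegative adjoint solutions in $\bR^n$ satisfy the reverse H\"older inequality with exponent $n/(n-1)$, with a constant depending only on $n$ and $\nu$. Hence $W\in A_q$ for some $q=q(d,\nu)$, and \eqref{Ainf} follows.
\end{proof}

\subsection{A weighted Carleson inequality}
From now on $I$ and $J$ denote dyadic cubes in $\bR^{d-1}$. The side length of $I$ is $\ell(I)$, and $3I$ is its concentric triple.

\begin{lemma}\label{lem-carl}
Let $W$ satisfy \eqref{Ainf}, let $c$ be a bounded measurable vector-valued function on $\bR^{d-1}$, and let $\sigma\in(0,1]$. For each $I$ there are a vector $c_I$ in the closed convex hull of the range of $c$ and a number $\kappa_I\ge0$ such that
\[
\Big|\int(c-c_I)\,\phi\,W\Big|\le\kappa_I\,\ell(I)^\sigma[\phi]_\sigma\,W(I)
\]
for all $\phi\in C^\sigma(\bR^{d-1})$ supported in $3I$, and
\[
\sum_{J\subset I}\kappa_J^2|J|\le N|I| .
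\]
The constant $N$ depends only on $d$, $\sigma$, $\|c\|_{L_\infty}$, and the constants in \eqref{Ainf}.
\end{lemma}

\begin{proof}
By the one-third trick, there are $3^{d-1}$ shifted dyadic grids such that each $3I$ lies in a cube $R_I$ of one of them, with $\ell(R_I)\le18\ell(I)$. Fix one grid, and denote its cubes by $R$ and $S$. Let $\langle c\rangle_R$ be the average of $c$ on $R$ with respect to $W$. Put
\[
m_S=\sum_{S'\text{ child of }S}\big(\langle c\rangle_{S'}-\langle c\rangle_S\big)\mathbf 1_{S'},\qquad
t_R^2=\frac1{W(R)}\sum_{S\subset R}\Big(\frac{\ell(S)}{\ell(R)}\Big)^{\sigma}\int|m_S|^2W .
\]
The functions $m_S$ have mean zero and are orthogonal in $L_2(W)$. Their sum over $S\subset R$ is $(c-\langle c\rangle_R)\mathbf 1_R$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mart}
\Big|\int_R(c-\langle c\rangle_R)\phi W\Big|\le N[\phi]_\sigma\sum_{S\subset R}\ell(S)^\sigma\int|m_S|W\le N\,t_R\,\ell(R)^\sigma[\phi]_\sigma W(R).
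\end{equation}
Summing a geometric series and using orthogonality, we get for every $R_0$
\[
\sum_{R\subset R_0}t_R^2W(R)\le N\sum_{S\subset R_0}\int|m_S|^2W\le N_0W(R_0).
\]

Next we replace $W$ by the Lebesgue measure in this bound. It suffices to do so after setting all but finitely many $t_R$ equal to zero. Then
\[
C:=\sup_{R_0}|R_0|^{-1}\sum_{R\subset R_0}t_R^2|R|<\infty .
\]
Given $R_0$, consider the maximal cubes $S\subset R_0$ for which $\sum_{S\subset R\subset R_0}t_R^2>MN_0$. Their union has $W$-measure at most $W(R_0)/M$. By \eqref{Ainf}, its Lebesgue measure is at most $|R_0|/2$ if $M$ is large. The cubes $R\subset R_0$ that lie in none of these $S$ contribute at most $MN_0|R_0|$ to $\sum t_R^2|R|$. Hence $C\le MN_0+C/2$, so that $C\le2MN_0$.

Now take $c_I=\langle c\rangle_{R_I}$ and $\kappa_I=Nt_{R_I}$. The first assertion follows from \eqref{mart}, because $W(R_I)\le NW(I)$ by \eqref{Ainf}. For the second, note that each $R$ equals $R_J$ for boundedly many $J$. Moreover, in each grid the cubes $R_J$ with $J\subset I$ lie in boundedly many cubes of side $32\ell(I)$.
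\end{proof}

\subsection{Bellman equations}
We quote the Evans--Krylov theory in the following form. See \cite[Theorem 17.18]{GT} for existence and \cite{Sa,Ca} for the estimate.

\begin{theorem}\label{thm-EK}
There is $\gamma=\gamma(d,\nu)\in(0,1)$ such that the following holds. Let
\[
\cF v=\inf_\tau\big(a^\tau_{ij}D_{ij}v+\beta_i^\tau D_iv\big),
\]
where each $a^\tau$ satisfies \eqref{ell}. Suppose that $a^\tau$, $\beta^\tau$, and $V\ge0$ are bounded in $C^2$ by $K$, uniformly in $\tau$. In a bounded convex domain $D$, the equation $\cF v=Vv$ with continuous boundary data has a solution in $C^{2,\gamma}_{\mathrm{loc}}(D)\cap C(\overline D)$. If $\cF v-Vv=h$ in $B_1$, then
\[
\|v\|_{C^{2,\gamma}(B_{1/2})}\le N(d,\nu,K)\big(\|v\|_{L_\infty(B_1)}+\|h\|_{C^\gamma(B_1)}\big).
\]
\end{theorem}

\section{Equations with coefficients satisfying a weak Carleson condition}\label{sec3}

In this section $a$ and $b$ may depend on all variables. They are smooth in the open half space and satisfy \eqref{ell}, but not necessarily \eqref{hit}. The exponent $\gamma$ is that of Theorem \ref{thm-EK}. We denote by $\cK$ the convex set of constant pairs $(\bar a,\bar b)$ that satisfy both \eqref{ell} and \eqref{hit}.

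For a dyadic cube $I$ with $\ell=\ell(I)$, define the Whitney box and its enlargements
\[
Q_I=I\times[\ell,2\ell),\qquad Q_I^j=\{x:\operatorname{dist}_\infty(x,Q_I)<j\ell/10\},\quad j=1,2,3,4,
\]
where $\operatorname{dist}_\infty$ is the distance in the maximum norm. The boxes $Q_I^4$ have bounded overlap. We write $I\sim J$ if $Q_I^3\cap Q_J^3\ne\emptyset$. In that case $\ell(J)/\ell(I)\in[1/2,2]$. Fix a partition of unity $\sum_I\chi_I=1$ on $\bR^d_+$ such that
\[
0\le\chi_I\in C_0^\infty(Q_I^1),\qquad \chi_I\ge N^{-1}\text{ on }Q_I,\qquad |D^j\chi_I|\le N\ell^{-j}\quad(j\le2).
\]

\begin{assumption}\label{ass1}
For each $I$ there are $(\bar a_I,\bar b_I)\in\cK$ and $\kappa_I\ge0$ such that
\begin{equation}\label{weak}
\Big|\int(a-\bar a_I)hG\Big|+\Big|\int(b-\bar b_I)hG\Big|\le\kappa_I\big(\|h\|_{L_\infty}+\ell(I)^\gamma[h]_\gamma\big)\int_{Q_I}G
\end{equation}
for every positive adjoint solution $G$ of $\cL$ in $Q_I^4$ and every $h\in C^\gamma$ compactly supported in $Q_I^2$. Moreover, $\sum_{J\subset I}\kappa_J^2|J|\le K|I|$ for all $I$.
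\end{assumption}

\begin{assumption}\label{ass2}
There is $s>0$ such that for each $y\in\partial\bR^d_+$ one can find $\Psi_y\in C^2(\bR^d_+)$ with $\cL\Psi_y\le0$ and $K^{-1}|x-y|^s\le\Psi_y(x)\le K|x-y|^s$.
\end{assumption}

\begin{theorem}\label{thm-crit}
Under Assumptions \ref{ass1} and \ref{ass2}, the elliptic measure of $\cL$ satisfies \eqref{upper} and \eqref{lower}, with $p_0$ and $N$ depending only on $d,\nu,K$, and $s$.
\end{theorem}

When \eqref{hit} holds, one admissible choice in \eqref{weak} is $\kappa_I=N\operatorname{osc}_{Q_I^2}(a,b)$. So Assumption \ref{ass1} is weaker than the usual Carleson condition on the oscillation.

\subsection{A logarithmic estimate for positive solutions}
We begin with two observations. Let $G$ be a positive adjoint solution in $Q_I^4$, and let $\ell=\ell(I)$. Iterating the doubling property in Lemma \ref{lem-adj}, we find $k=k(d,\nu)\ge1$ such that
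\begin{equation}\label{doub}
N^{-1}(\rho/\ell)^{2k}\int_{Q_I}G\le\int_{B_\rho(z)}G\le N\int_{Q_I}G\qquad\text{for }z\in Q_I^3,\ 0<\rho\le\ell/20 .
\end{equation}

Next, define
\[
(\bar a,\bar b)=\sum_I\chi_I(\bar a_I,\bar b_I),\qquad
\bar\cL_I=(\bar a_I)_{ij}D_{ij}+x_d^{-1}(\bar b_I)_iD_i,\qquad \bar\cL=\sum_I\chi_I\bar\cL_I .
\]
The pair $(\bar a,\bar b)$ takes values in $\cK$. If $Q_I^1$ meets $Q_J^1$, then $Q_I^2\cap Q_J^2$ contains a ball of radius $\ell/20$. Apply \eqref{weak} for both $I$ and $J$, with $h$ a bump function on this ball and $G$ a Green function with a distant pole. By \eqref{doub} we obtain $|\bar a_I-\bar a_J|+|\bar b_I-\bar b_J|\le N(\kappa_I+\kappa_J)$. Since $\sum_ID\chi_I=0$, this gives
\begin{equation}\label{kap}
x_d\big(|D\bar a|+|D\bar b|\big)\le N\kappa,\qquad\text{where }\kappa:=\sum_I\kappa_I\mathbf 1_{Q_I^1}.
\end{equation}

Fix $0\le\zeta\in C_0^\infty(B_1')$ with $\int\zeta=1$ and $\zeta>0$ on $\overline{B'_{1/2}}$. The next proposition is the main step of the paper.

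\begin{proposition}\label{prop-log}
Suppose that Assumption \ref{ass1} holds, and let $u>0$ satisfy $\cL u=0$ in $\bR^d_+$. Let $x_0'\in\bR^{d-1}$, and let $r$ and $\varepsilon\le r/64$ be integer powers of $2$. Then
\[
\int\zeta(y')\log u(x_0'+ry',\varepsilon)\,dy'\le\log u(x_0',3r)+N(d,\nu,K).
\]
\end{proposition}

\begin{proof}
After a dyadic dilation we may assume that $r=1$. Put
\[
X=(x_0',3),\qquad D=\{x:\ |x'-x_0'|_\infty<4,\ \varepsilon<x_d<4\}.
\]
Let $\cA$ be the finite family of cubes $I$ that meet $\{|x'-x_0'|_\infty<2\}$ and satisfy $8\varepsilon\le\ell(I)\le1$. For $I\in\cA$ we have
\[
\overline{Q_I^4}\subset D\cap\{4\varepsilon<x_d<5/2\}.
\]
Let $\kappa_0\in(0,1)$ be a number to be chosen, and set $\cG=\{I\in\cA:\kappa_I\le\kappa_0\}$. In Steps 1--3 the constants $N$ depend only on $d$ and $\nu$. In particular, they do not depend on $\kappa_0$.

\smallskip
\noindent\textbf{Step 1: an auxiliary function.}
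Let $\cP v=\inf(A_{ij}D_{ij}v+x_d^{-1}B_iD_iv)$, where the infimum is over all constant pairs $(A,B)$ satisfying \eqref{ell}. Define
\[
\theta=1-\sum_{I\in\cG}\chi_I,\qquad
\cF v=\sum_{I\in\cG}\chi_I\bar\cL_Iv+\theta\,\cP v,\qquad
V=\frac1{\kappa_0}\sum_{I\in\cG}\frac{\kappa_I^2}{\ell(I)^2}\,\chi_I .
\]
Since $\theta\ge0$, $\cF$ is a Bellman operator. Since $\kappa_I^2/\kappa_0\le1$ for $I\in\cG$, the coefficients of $\cF$ and the function $V$, rescaled to any Whitney box, are bounded in $C^2$ by $N$. By Theorem \ref{thm-EK} there is a solution $\varphi$ of
\[
\cF\varphi=V\varphi\quad\text{in }D,\qquad\varphi=\sqrt u\quad\text{on }\partial D .
\]
It also solves a linear equation with bounded measurable coefficients. Hence it is positive and satisfies the Harnack inequality. Let $\varphi_I$ be its value at the center of $Q_I$. For $I\in\cA$, the Harnack inequality and Theorem \ref{thm-EK} give
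\begin{equation}\label{phi}
N^{-1}\varphi_I\le\varphi\le N\varphi_I,\qquad x_d|D\varphi|+x_d^2|D^2\varphi|\le N\varphi_I\qquad\text{in }Q_I^3 .
\end{equation}

We also claim that
\begin{equation}\label{bottom}
\varphi(x',x_d)\ge N^{-1}\sqrt{u(x',\varepsilon)}\qquad\text{if }|x'-x_0'|<1,\ 16\varepsilon\le x_d\le32\varepsilon .
\end{equation}
Indeed, let $z=(x',3\varepsilon/4)$. In $D\cap B_{\varepsilon/2}(z)$ we have $\cP\varphi=0$ and $|y-z|\ge\varepsilon/4$. On the flat part of the boundary of this set, $\varphi\ge N^{-1}\sqrt{u(x',\varepsilon)}$ by the Harnack inequality for $u$. For large $M=M(d,\nu)$, the function $e^{-M|y-z|^2/\varepsilon^2}-e^{-M/4}$ is a subsolution for $\cP$ in this set. Comparing $\varphi$ with a multiple of it, we get the required bound at $(x',9\varepsilon/8)$. The Harnack inequality for $\varphi$ then gives \eqref{bottom}.

\smallskip
\noindent\textbf{Step 2: a local estimate.}
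Let $G$ be the Green function of $\cL$ in $D$ with its first variable fixed at $X$. It is a positive adjoint solution in $D\setminus\{X\}$. For $I\in\cG$ and $\ell=\ell(I)$, put
\[
\mu_I=\ell^{-2}\int_{Q_I}G,\qquad \tau_I=\frac1{\kappa_0}\sum_{J\in\cG,\ J\sim I}\kappa_J^2,
\]
\[
E_I=\sum_{j=1}^2\ell^j\Big(\sup_{Q_I^1}|D^j\varphi|+\ell^\gamma[D^j\varphi]_{\gamma,Q_I^1}\Big).
\]
We claim that
\begin{equation}\label{local}
\mu_IE_I^2\le N\int_{Q_I^3}|D\varphi|^2G+N\mu_I\tau_I^2\varphi_I^2 .
\end{equation}

By scaling we may take $\ell=1$. By \eqref{phi}, $\|V\varphi\|_{C^1(Q_I^3)}\le N\tau_I\varphi_I$. Let $B_\rho(z)\subset Q_I^3$. Applying Theorem \ref{thm-EK} to the equation $\cF(\varphi-\varphi(z))=V\varphi$, we obtain
\begin{equation}\label{sch}
\rho\sup_{B_{\rho/2}(z)}|D^2\varphi|+\rho^{1+\gamma}[D^2\varphi]_{\gamma,B_{\rho/2}(z)}\le N\sup_{B_\rho(z)}|D\varphi|+N\tau_I\varphi_I .
\end{equation}
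Let $\delta(x)=\operatorname{dist}(x,\partial Q_I^3)$, and let $S$ be the maximum of $\delta^k|D\varphi|$ on $Q_I^3$, with $k$ from \eqref{doub}. By \eqref{sch}, $E_I\le N(S+\tau_I\varphi_I)$. So it remains to estimate $S$, and we may assume that $S>0$.

Let the maximum be attained at $z$, and put $\rho=\delta(z)/2$. Then $|D\varphi|\le2^k|D\varphi(z)|$ in $B_\rho(z)$. If $|D\varphi(z)|\le\tau_I\varphi_I$, then $S\le N\tau_I\varphi_I$, and \eqref{local} follows. Otherwise \eqref{sch} gives $|D^2\varphi|\le N|D\varphi(z)|/\rho$ in $B_{\rho/2}(z)$. Hence $|D\varphi|\ge|D\varphi(z)|/2$ in $B_{\rho/N}(z)$. By \eqref{doub},
\[
\int_{Q_I^3}|D\varphi|^2G\ge N^{-1}\rho^{2k}|D\varphi(z)|^2\mu_I\ge N^{-1}S^2\mu_I .
\]
This proves \eqref{local}.

\smallskip
\noindent\textbf{Step 3: comparison with $u$.}
We show that, for a suitable $\kappa_0=\kappa_0(d,\nu)$,
\begin{equation}\label{comp}
\varphi(X)^2\le u(X).
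\end{equation}
Since $\cL\varphi\ge\cP\varphi$, the equation for $\varphi$ gives
\[
\cL\varphi\ge V\varphi+\sum_{I\in\cG}\chi_I(\cL-\bar\cL_I)\varphi .
\]
Let $U=\bigcup_{I\in\cG}Q_I^3$. Then $\cL(\varphi^2)\ge2H$ in $D$, where
\[
H=\nu|D\varphi|^2\mathbf 1_U+V\varphi^2+\sum_{I\in\cG}\chi_I\varphi\,(\cL-\bar\cL_I)\varphi .
\]
The function $H$ is bounded and has compact support in $D\setminus\{X\}$. As $\varphi^2=u$ on $\partial D$, the maximum principle gives $u(X)-\varphi(X)^2\ge2\int GH$. It therefore suffices to prove that $\int GH\ge0$.

Set
\[
T_1=\int_U|D\varphi|^2G,\qquad T_2=\sum_{I\in\cG}\kappa_I^2\varphi_I^2\mu_I .
\]
The first two terms of $H$ contribute at least $\nu T_1+T_2/(N\kappa_0)$ to $\int GH$. For the third term we use \eqref{weak} with $h=\chi_I\varphi D_{ij}\varphi$ and with $h=\chi_I\varphi D_i\varphi/x_d$. This yields
\[
\Big|\int G\,\chi_I\varphi\,(\cL-\bar\cL_I)\varphi\Big|\le N\kappa_I\varphi_IE_I\mu_I .
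\]
Because $\tau_I\le N\kappa_0$, we have
\[
\tau_I^2\le N\kappa_0\tau_I=N\sum_{J\in\cG,\,J\sim I}\kappa_J^2 .
\]
For $I\sim J$ in $\cG$, the numbers $\mu_I\varphi_I^2$ and $\mu_J\varphi_J^2$ are comparable, by \eqref{doub} and \eqref{phi}. Summing \eqref{local}, we thus find $\sum_{I\in\cG}\mu_IE_I^2\le N(T_1+T_2)$. By the Cauchy--Schwarz and Young inequalities,
\[
\int GH\ge\nu T_1+\frac{T_2}{N\kappa_0}-NT_2^{1/2}(T_1+T_2)^{1/2}\ge\Big(\frac1{N\kappa_0}-N\Big)T_2 .
\]
We fix $\kappa_0$ so small that the right-hand side is nonnegative. This proves \eqref{comp}.

\smallskip
\noindent\textbf{Step 4: a lower bound for $\varphi(X)$.}
Choose a smooth function $\xi(x_d)$ that vanishes outside $(16\varepsilon,1)$, increases from $0$ to $1$ on $[16\varepsilon,32\varepsilon]$, equals $1$ on $[32\varepsilon,1/2]$, and decreases on $[1/2,1]$. Put $\eta(x)=\zeta(x'-x_0')\xi(x_d)$. Then $\int|D\eta|\le N$.

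If $Q_I^1$ meets the support of $\eta$, then $I\in\cA$. Hence, on this support, \eqref{phi} is available, $\theta\le\kappa^2/\kappa_0^2$, and $V\le N\kappa^2/x_d^2$. Assumption \ref{ass1} also gives
\begin{equation}\label{carl}
\int\eta\,\frac{\kappa^2}{x_d}\,dx\le N\sum_{I\in\cA}\kappa_I^2|I|\le NK .
\end{equation}
By \eqref{phi}, on the support of $\eta$,
\[
\bar\cL\varphi=V\varphi+\sum_{I\notin\cG}\chi_I(\bar\cL_I-\cP)\varphi\le V\varphi+N\theta x_d^{-2}\varphi\le N\kappa^2x_d^{-2}\varphi .
\]
So $v=\log\varphi$ satisfies there
\begin{equation}\label{logeq}
\bar\cL v\le N\kappa^2x_d^{-2}-\nu|Dv|^2,\qquad x_d|Dv|\le N .
\end{equation}

Let $m=(\bar a_{dd}-\bar b_d)^{-1}$ and $q_j=m(\bar a_{dj}-\bar b_j)$. Then $q_d=1$, and $N^{-1}\le m\le N$ because $(\bar a,\bar b)\in\cK$. Integration by parts gives
\[
\int x_d\,m\,\eta\,\bar\cL v=-\int\eta\,q_jD_jv-\int x_d\,D_i(\eta m\bar a_{ij})D_jv .
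\]
For $j<d$, we insert $1=D_dx_d$ and integrate by parts first in $x_d$ and then in $x_j$:
\[
\int\eta q_jD_jv=-\int x_dD_d(\eta q_j)D_jv+\int x_dD_j(\eta q_j)D_dv\qquad\text{(no summation)}.
\]
The term with $j=d$ is $-\int\eta D_dv=\int vD_d\eta$. Using \eqref{kap}, we conclude that
\[
\int vD_d\eta\le\int x_d\,m\,\eta\,\bar\cL v+N\int\big(x_d|D\eta|+\kappa\eta\big)|Dv| .
\]
Now we insert \eqref{logeq}. The integral of $x_d|D\eta||Dv|$ is at most $N$. By Young's inequality,
\[
N\kappa|Dv|\le\nu\,m\,x_d|Dv|^2+N'\kappa^2/x_d .
\]
Together with \eqref{carl}, this yields
\[
\int v(x)\,\zeta(x'-x_0')\,\xi'(x_d)\,dx\le N(d,\nu,K).
\]
On $[16\varepsilon,32\varepsilon]$, the function $\xi'$ is nonnegative with integral $1$, and $v\ge\frac12\log u(x',\varepsilon)-N$ by \eqref{bottom}. On $[1/2,1]$, it is nonpositive with integral $-1$, and $v\le v(X)+N$ by the Harnack inequality. Therefore
\[
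\tfrac12\int\zeta(x'-x_0')\log u(x',\varepsilon)\,dx'\le\log\varphi(X)+N .
\]
Combining this with \eqref{comp} proves the proposition.
\end{proof}

\subsection{Estimates of the elliptic measure}\label{sec-measure}
Assumption \ref{ass2} has the following standard consequences. Subtracting $\delta\Psi_0$ and letting $\delta\to0$, we see that the maximum principle holds for bounded subsolutions in every open subset of $\bR^d_+$.

For bounded continuous $f$, solve the Dirichlet problem with data $f(x')$ in bounded smooth domains exhausting $\bR^d_+$. The barriers $\Psi_y$ show that a limit of these solutions attains the data $f$ continuously. This limit is the unique bounded solution of \eqref{dir}. Comparison with $KR^{-s}\Psi_{(x',0)}$ shows that it is represented by probability measures $\omega^x$ with
\begin{equation}\label{tail}
\omega^x\big(\bR^{d-1}\setminus B'_R(x')\big)\le K^2(x_d/R)^s .
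\end{equation}
For each Borel set $E$, the function $x\mapsto\omega^x(E)$ is a solution.

\begin{proof}[Proof of Theorem \ref{thm-crit}]
We first prove \eqref{lower}. Given $x$, choose a power $r$ of $2$ in $[2x_d,4x_d)$. Let $f$ be bounded and continuous with $\inf f>0$. Letting $\varepsilon\to0$ in Proposition \ref{prop-log} and using the Harnack inequality, we get
\[
\exp\int\zeta(y')\log f(x'+ry')\,dy'\le N_1\int f\,d\omega^x
\]
with some $N_1\ge1$. By monotone convergence this also holds for $f=\delta+\mathbf 1_O$, where $O$ is open and $\delta\in(0,1)$.

Let $E\subset\Delta(x)$ with $|E|>0$, and put
\[
t=\int\zeta(y')\mathbf 1_E(x'+ry')\,dy'\ge N^{-1}|E|/|\Delta(x)| .
\]
Taking the infimum over open sets $O\supset E$, we obtain $\delta^{1-t}\le N_1(\delta+\omega^x(E))$. The choice $\delta=(2N_1)^{-1/t}$ gives $\omega^x(E)\ge\delta$, which is \eqref{lower}.

We turn to \eqref{upper}. For an open set $E\subset\bR^{d-1}$, let
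\[
\Theta(x)=\sup_{R\ge x_d}\frac{|E\cap B'_R(x')|}{|B'_R|}.
\]
This function is continuous in $\bR^d_+$, since $\Theta(y)\le(1+2|x-y|/y_d)^{d-1}\Theta(x)$. It equals $1$ near every point of $E\times\{0\}$. We claim that for some $\beta=\beta(d,\nu,K,s)\in(0,1)$,
\begin{equation}\label{power}
\omega^x(E)\le N\,\Theta(x)^\beta .
\end{equation}
Let $u$ be the solution with continuous data $f$, where $0\le f\le\mathbf 1_E$. Put $S(\lambda)=\sup\{u(x):\Theta(x)\le\lambda\}$, with $\sup\emptyset=0$.

Suppose that $\Theta(x)\le\lambda$, and let $O=\{\cM\mathbf 1_E>M\lambda\}$ with $M>3^{d-1}$. In a ball that meets $\Delta(x)$ and has radius at least $x_d$, the density of $E$ is at most $3^{d-1}\lambda$. Every smaller ball that meets $\Delta(x)$ lies in $B'_{3x_d}(x')$. So the weak type inequality gives $|O\cap\Delta(x)|\le|\Delta(x)|/2$ if $M=M(d)$ is large. Applying \eqref{lower} to $\Delta(x)\setminus O$, we get
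\[
\omega^x(O)\le1-c_0
\]
for some $c_0=c_0(d,\nu,K)\in(0,1)$.

Choose $R_0\ge1$ with $K^2R_0^{-s}\le c_0/2$, and put $M_1=2MR_0^{d-1}$. Assume that $M_1\lambda<1$. If $\Theta(y)=M_1\lambda$, then for some $R\ge y_d$ the density of $E$ in $B'_{R_0R}(y')$ exceeds $M\lambda$. This ball lies in $O$, so $\omega^y(O)\ge1-c_0/2$ by \eqref{tail}. Hence
\[
u(y)\le\frac{S(M_1\lambda)}{1-c_0/2}\,\omega^y(O)
\]
on the part of the boundary of $\{\Theta<M_1\lambda\}$ that lies in $\bR^d_+$. The rest of this boundary does not meet $E\times\{0\}$, so $u=0$ there. By the maximum principle the inequality holds at $x$. Thus
\[
S(\lambda)\le\frac{1-c_0}{1-c_0/2}\,S(M_1\lambda)\qquad\text{whenever }M_1\lambda<1 .
\]
Since $S\le1$, iteration gives $S(\lambda)\le N\lambda^\beta$. Taking the supremum over $f$ proves \eqref{power}.

Finally, let $p_0=2/\beta$, and let $A$ be the supremum on the right-hand side of \eqref{upper}. We may assume that $A>0$. For the open set $E=\{|f|>t\}$ we have $\Theta(x)\le(A/t)^{p_0}$. By \eqref{power},
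\[
\int|f|\,d\omega^x\le A+N\int_A^\infty(A/t)^2\,dt\le NA .
\]
The theorem is proved.
\end{proof}

\section{Equations with coefficients depending only on the $x'$-variable}\label{sec4}

We now verify the assumptions of Theorem \ref{thm-crit}. Because of the drift, the function $W$ from Lemma \ref{lem-W} need not be an adjoint solution of $\cL$. We get around this by the classical device of adding variables.

\begin{lemma}\label{lem-ratio}
Let $a(x')$ and $b(x')$ be smooth and satisfy \eqref{ell}. Let $G$ be a positive adjoint solution of $\cL$ in $Q_I^4$, and put $g=G/W$. Then
\begin{equation}\label{ratio}
\sup_{Q_I^2}g+\ell(I)^\sigma[g]_{\sigma,Q_I^2}\le N\inf_{Q_I^2}g,
\end{equation}
where $N$ and $\sigma\in(0,\gamma]$ depend only on $d$ and $\nu$.
\end{lemma}

\begin{proof}
By scaling, take $\ell(I)=1$. In the variables $(x,z)\in Q_I^4\times(-1,1)^2$, consider
\[
\widehat\cL=a_{ij}D_{ij}+\frac{b_i}{x_d}D_iD_{z_1}+\Lambda\big(D_{z_1}^2+D_{z_2}^2\big).
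\]
This operator has no lower-order terms, and it is uniformly elliptic if $\Lambda=\Lambda(\nu)$ is large. Its coefficients do not depend on $z$, and $a_{ij}W$ does not depend on $x_d$. Therefore
\[
\widehat\cL^*W=\sum_{i,j<d}D_{ij}(a_{ij}W)=0,\qquad
\widehat\cL^*\big(e^{-z_1}\cos z_2\,G\big)=e^{-z_1}\cos z_2\,\cL^*G=0 .
\]
Apply Lemma \ref{lem-adj} in dimension $d+2$ to these two positive adjoint solutions, in small balls centered on $Q_I^2\times\{0\}$. Setting $z=0$ gives \eqref{ratio}.
\end{proof}

\begin{lemma}\label{lem-ver}
Let $W$ satisfy \eqref{Ainf}. Let $c_I$ and $\kappa_I$ be given by Lemma \ref{lem-carl} for a bounded function $c(x')$ and an exponent $\sigma\le\gamma$. If $G=gW$ and $g>0$ satisfies \eqref{ratio}, then
\[
\Big|\int(c-c_I)hG\,dx\Big|\le N\kappa_I\big(\|h\|_{L_\infty}+\ell(I)^\gamma[h]_\gamma\big)\int_{Q_I}G
\]
for all $h\in C^\gamma$ compactly supported in $Q_I^2$.
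\end{lemma}

\begin{proof}
Normalize $h$ so that the expression in parentheses equals $1$. For each fixed $x_d$, the function $\phi=(hg)(\cdot,x_d)$, extended by zero, is supported in $3I$ and satisfies
\[
\ell(I)^\sigma[\phi]_\sigma\le N\inf_{Q_I^2}g .
\]
Apply Lemma \ref{lem-carl} and integrate in $x_d$. The left-hand side is then at most $N\kappa_I\ell(I)W(I)\inf_{Q_I^2}g$, which is at most $N\kappa_I\int_{Q_I}G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose first that the coefficients are smooth. We apply Lemmas \ref{lem-ratio} and \ref{lem-ver} with $c=(a,b)$. Since $\cK$ is closed and convex, $c_I\in\cK$. So Assumption \ref{ass1} holds with $K=K(d,\nu)$.

For Assumption \ref{ass2}, let $s=\nu^2/2$. By \eqref{hit} and the inequality $|x-y|\ge x_d$ for $y\in\partial\bR^d_+$,
\[
\cL x_d^s=s\big(sa_{dd}-(a_{dd}-b_d)\big)x_d^{s-2}\le-\tfrac12s\nu\,x_d^{s-2},\qquad \cL|x-y|^s\le Nx_d^{s-2}.
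\]
Thus $\Psi_y=|x-y|^s+Mx_d^s$ is a barrier when $M=M(d,\nu)$ is large. Theorem \ref{thm-crit} now gives \eqref{upper} and \eqref{lower}.

Now let the coefficients be measurable, and let $\cL_n$ be smooth approximating operators, obtained for instance by mollification in $x'$. The barriers are the same for all $n$. Together with the Krylov--Safonov estimate, they show that the solutions $u_n$ with fixed bounded continuous data are locally equicontinuous in $\overline{\bR^d_+}$. By \eqref{tail}, the measures $\omega_n^x$ are tight. So elliptic measures exist. We fix one, along with its approximating sequence.

(i) The estimate \eqref{upper} passes to the weak limit. The estimate \eqref{lower} passes to the limit for compact $E$, and then extends to Borel sets by inner regularity. By \eqref{upper},
\[
\int|f|\,d\omega^x\le Nx_d^{-(d-1)/p_0}\|f\|_{L_{p_0}} .
\]
Hence $\omega^x$ has a density with the stated bound. If $|E|>0$, then \eqref{lower} gives $\omega^y(E)>0$ for some $y$. The Harnack inequality also passes to the limit, so $\omega^x(E)>0$ for every $x$.

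(ii) Let $f$ be continuous with compact support. Then $u$ attains its boundary values continuously, and \eqref{upper} gives
\[
u^*\le N\big(\cM|f|^{p_0}\big)^{1/p_0}.
\]
The estimate follows because $\cM$ is bounded on $L_{p/p_0}(w)$. It extends to all $f\in L_p(w)$ by density and Fatou's lemma. The maximal estimate then gives nontangential convergence almost everywhere in the usual way.

(iii) Let $\tilde u(x)=\int f\,d\omega^x=\lim u_n(x)$, and let $\delta>0$. The function $\tilde u-u-\delta(\Psi_0+1)$ is at most $-\delta/2$ outside a compact subset of $\bR^d_+$. Let $D\Subset\bR^d_+$ be any smooth domain containing this subset. For large $n$, the function $u_n-u-\delta(\Psi_0+1)$ is negative on $\partial D$, and
\[
\cL_n\big(u_n-u-\delta(\Psi_0+1)\big)\ge(\cL-\cL_n)u .
\]
The right-hand side tends to $0$ in $L_d(D)$. The Aleksandrov maximum principle gives $\tilde u-u\le\delta(\Psi_0+1)$. Letting $\delta\to0$, and then arguing with $-u$, we get $u=\tilde u$.
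\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In this proof the constants may also depend on $\|D\psi\|_{L_\infty}$. Assume first that $a$ is smooth. We use the mapping of Dahlberg, Kenig, Ne\v cas, and Stein; see \cite{KP}. Let $\eta\ge0$ be a mollifier supported in $B'_{1/4}$, let $\Lambda=1+\|D\psi\|_{L_\infty}$, and define
\[
\rho(y)=\Lambda y_d+\int\psi(y'-y_dz')\eta(z')\,dz',\qquad\Phi(y)=(y',\rho(y)).
\]
Then $1\le D_d\rho\le2\Lambda$ and $y_d|D^2\rho|\le N$. The map $\Phi$ is a smooth bi-Lipschitz map of $\bR^d_+$ onto $\Omega$, and $y_d\le\rho(y)-\psi(y')\le2\Lambda y_d$.

For $y\in Q_I^2$, each entry of $y_dD^2\rho(y)$ has the form $\int D\psi\cdot\phi_y$. Here $\phi_y$ has mean zero, is supported in $B'_{y_d/4}(y')\subset3I$, and satisfies $[\phi_y]_1\le N\ell(I)^{-d}$. Lemma \ref{lem-carl}, with weight $1$, $c=D\psi$, and $\sigma=1$, gives numbers $\kappa_I'$ such that
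\begin{equation}\label{graph}
y_d|D^2\rho|\le\kappa'_I\quad\text{in }Q_I^2,\qquad\sum_{J\subset I}(\kappa'_J)^2|J|\le N|I| .
\end{equation}

In the variable $y$, the operator $\cL$ becomes an operator $\widetilde\cL$ of the form \eqref{op}, with
\[
\tilde a(y)=P(y)a(y')P(y)^T,\qquad P=(D\Phi)^{-1},\qquad|\tilde b|\le Ny_d|D^2\rho| .
\]
These coefficients satisfy \eqref{ell} with a smaller constant, which we also use to define $\cK$ and $\gamma$. Since $W(x')$ is an adjoint solution of $\cL$, the function $W(y')D_d\rho(y)$ is an adjoint solution of $\widetilde\cL$. By Lemma \ref{lem-adj} and the bounds on $\rho$, every positive adjoint solution of $\widetilde\cL$ in $Q_I^4$ has the form $gW$ with $g$ satisfying \eqref{ratio}.

Let $a_I$ and $\kappa_I$ be given by Lemma \ref{lem-carl} for $c=a$ and the weight $W$. Let $P_I$ be the value of $P$ at the center of $Q_I$, and take
\[
\bar a_I=P_Ia_IP_I^T,\qquad\bar b_I=0 .
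\]
This pair belongs to $\cK$. By \eqref{graph}, $|\tilde a-P_IaP_I^T|+|\tilde b|\le N\kappa_I'$ in $Q_I^2$. Lemma \ref{lem-ver} and \eqref{doub} now give \eqref{weak} for $\widetilde\cL$, with $N(\kappa_I+\kappa'_I)$ in place of $\kappa_I$. So Assumption \ref{ass1} holds.

For Assumption \ref{ass2} we use a cone barrier as in \cite{Mi}. Place a boundary point at the origin. Then $\Omega$ avoids a fixed cone around $-e_d$. Let $t(x)=1-x_d/|x|$. On the unit sphere, $a_{ij}D_{ij}t\ge N^{-1}$ near $e_d$. On the rest of the sphere outside the cone, $|Dt|\ge N^{-1}$. Hence $a_{ij}D_{ij}e^{Mt}\ge|x|^{-2}$ outside the cone if $M$ is large. It follows that
\[
\Psi=|x|^s\big(1+e^{2M}-e^{Mt}\big)
\]
is a supersolution in $\Omega$ when $s>0$ is small. Its composition with $\Phi$ is the required barrier.

Theorem \ref{thm-crit} therefore applies to $\widetilde\cL$. Since $y_d$ is comparable to $x_d-\psi(x')$, the Harnack inequality transfers \eqref{upper} and \eqref{lower} to $\Omega$. The barriers do not depend on $a$. So the passage to measurable coefficients and the proofs of (i)--(iii) are the same as for Theorem \ref{thm1}.
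\end{proof}

\end{document}
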